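# WKB asymptotics of Stokes matrices in every rank: periods and crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the small-$\epsilon$ behaviour of the Stokes matrices of $\epsilon F'=(\mathrm iu-A/2\pi\mathrm iz)F$ with Hermitian coefficients. For every rank, every regular $u$, and all $A$ in an open set of full measure, the minor coordinates have complete WKB expansions. Their growth rates are periods of the spectral curve. This proves the main conjecture of Alekseev, Neitzke, Xu and Zhou. For the quantum equation of any semisimple Lie algebra, we prove that the Stokes matrices converge to the crystal operators on the eigenlines of the shift of argument algebra. This is an unconditional, corrected form of Xu's WKB–crystal correspondence.

## 1. Introduction

Let $u,A$ be Hermitian matrices, let $\epsilon>0$, and consider
$$\epsilon\frac{dF}{dz}=\Big(\mathrm iu-\frac{A}{2\pi\mathrm iz}\Big)F.\tag{1}$$
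Its Stokes matrices are a triangular matrix $S=S(u,A;\epsilon)$ and its adjoint $S^*$ (see §2). Xu [X1] showed that the quantum version of $S$ yields representations of $U_q(\mathfrak{gl}_n)$. His stated goal is to describe the limit $\epsilon\to0$, which he records as open in rank greater than two.

### 1.1 The classical problem

Let $u=\operatorname{diag}(u_1,\dots,u_n)$ with $u_1<\dots<u_n$. Write $H^{(k)}$ for the upper left $k\times k$ corner of a matrix $H$. For Hermitian $H$, let $\lambda_1^{(k)}(H)\ge\dots\ge\lambda_k^{(k)}(H)$ be the eigenvalues of $H^{(k)}$. Let $\Delta_i^{(k)}$ be the minor with rows $1,\dots,i$ and columns $k-i+1,\dots,k$. The spectral curve and its periods are
$$\Sigma=\{(w,y):w\ne0,\ \det(y-A-wu)=0\},\qquad I(\gamma)=\frac1{2\pi\mathrm i}\oint_\gamma y\,\frac{dw}w .$$
In the notation of [ANXZ], $w=2\pi z$ and $I=-Z$.

The main conjecture of [ANXZ] says that, generically, $\log\Delta_i^{(k)}(S)$ has an asymptotic expansion in powers of $\epsilon$. It also says that the real parts of the leading coefficients are half-periods satisfying the rhombus, or equivalently interlacing, inequalities.

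That paper proves this for $n=2$. For all $n$, it proves the version in which one first passes to the degenerate *caterpillar limit* $u_1\ll\dots\ll u_n$, using Xu's formulas [X2]. For $n=3$, with $u$ near that limit and $A$ near diagonal, it derives the conjecture from the unproved exact WKB prediction. The recent work [L] also concerns the caterpillar limit. I know of no earlier proof at finite $u$ for any $n\ge3$.

**Theorem A.** *For every $n\ge2$ and every such $u$, there is an open set $\mathcal O_u\subset\operatorname{Herm}(n)$ whose complement has measure zero, with the following properties. Locally on $\mathcal O_u$, the curve $\Sigma$ is smooth and carries flat families of integral cycles $\gamma_j^{(k)}$, $1\le j\le k\le n$, with real periods $I_j^{(k)}$, such that:*

1. *$I_j^{(k+1)}>I_j^{(k)}>I_{j+1}^{(k+1)}$.*
2. *$\epsilon\log\lambda_j^{(k)}(S^*S)$ has a complete asymptotic expansion in powers of $\epsilon$. The expansion is the real part of the formal WKB period of $\gamma_j^{(k)}$, and its leading term is $I_j^{(k)}$.*
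3. *For a suitable branch of the logarithm,*
$$\log\Delta_i^{(k)}(S)\sim\epsilon^{-1}\delta_{-1}+\delta_0+\epsilon\delta_1+\cdots,\qquad \operatorname{Re}\delta_{-1}=\tfrac12\big(I_1^{(k)}+\dots+I_i^{(k)}\big).$$
4. *The $I_j^{(k)}$ are single-valued action variables on $\mathcal O_u$ for the Mishchenko–Fomenko integrable system $A\mapsto\det(y-A-wu)$. Each nonempty fibre of $I=(I^{(k)}_j)$ is one Liouville torus. The map $I$ and the Gelfand–Tsetlin map $\lambda=(\lambda^{(k)}_j)$ push Lebesgue measure forward to the same measure.*

*The expansions are locally uniform on $\mathcal O_u$.*

Parts 1 and 3 are the conjecture of [ANXZ].

### 1.2 The quantum problem

Let $\mathfrak g$ be semisimple or $\mathfrak{gl}_n$. Fix an invariant form that is positive on $\mathfrak h_{\mathbb R}$, with Casimir tensor $\Omega$. Let $V,W$ be finite-dimensional irreducible modules, unitary for the compact form. Let $\chi\in\mathfrak h_{\mathbb R}$ be dominant and regular. The quantum equation is (1) on $V\otimes W$ with
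$$(u,A)=(1\otimes\chi,\,-\Omega).$$

Fix a simple root $\alpha_i$ and an extremal weight $\mu$ of $W$ with $\langle\mu,\alpha_i^\vee\rangle=1$. For example, take the highest weight of the $i$-th fundamental module. Let $X_i\in\operatorname{End}V$ be the block of $S$ from $V\otimes W_\mu$ to $V\otimes W_{\mu-\alpha_i}$. It is defined up to a phase.

For $\mathfrak{gl}_n$ and $W=(\mathbb C^n)^*$ we have $-\Omega=\sum e_{kl}\otimes E_{kl}$. This is the equation of [X1] at real $q$, and $X_i=S_{i,i+1}$.

Halacheva, Kamnitzer, Rybnikov and Weekes [HKRW] labelled the eigenlines of the shift of argument algebra $\mathcal A_\chi\subset U(\mathfrak g)$ on $V$ by the crystal $\mathbf B$ of $V$. Choose unit eigenvectors $v_b$, $b\in\mathbf B$. Xu conjectured that $X_i$ tends to the crystal operator $\tilde e_i$. For $\mathfrak{gl}_n$ he proved this at the caterpillar point [X2]. At finite $\chi$ his result is conditional on an assumed asymptotic form [X1, Assumption 1].

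For $b\in\mathbf B$, let $p$ and $r$ be the largest integers with $\tilde e_i^{\,p}b\neq0$ and $\tilde f_i^{\,r}b\ne0$. Put $d=(\alpha_i,\alpha_i)/2$, and define $x_b\ge0$ by
$$x_b^2=e^{(d(r+1)-(\operatorname{wt}b,\mu))/\epsilon}\,\big(1-e^{-dp/\epsilon}\big)\big(1-e^{-d(r+1)/\epsilon}\big).\tag2$$

**Theorem B.** *For all $\mathfrak g,V,\chi,i$ as above, there are orthonormal bases $(v_b^\epsilon)_{b\in\mathbf B}$ of $V$ and phases $\zeta_b(\epsilon)$ such that*
$$X_i\,v_b^\epsilon=\zeta_b\,x_b\,v^\epsilon_{\tilde e_ib}\quad\text{for all }\epsilon>0,\qquad\text{and}\qquad v_b^\epsilon\to v_b\quad\text{as }\epsilon\to0 .$$
*Here $v_0=v_0^\epsilon=0$. In particular, the partial isometry in the polar decomposition of $X_i$ sends every $v_b$ to $\zeta_bv_{\tilde e_ib}+o(1)$.*

The correction from $v_b$ to $v_b^\epsilon$ is necessary. We show in §4.4 that Assumption 1 of [X1], taken literally, fails for $\mathfrak{gl}_3$.

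### 1.3 Method and scope

We move $u$ isomonodromically to a boundary point where $S$ is known. For small $\epsilon$ this is an adiabatic problem, and there are two obstacles.

- In the classical case, trajectories may meet resonances or singular spectral curves. We avoid small denominators by using formal WKB periods as first integrals. A volume argument then shows that almost all trajectories avoid singular curves.
- In the quantum case, eigenvalues of the adiabatic Hamiltonian can coincide identically. We show that the corresponding eigenlines do not couple, by adjoining a Verma module of infinitesimal highest weight.

The formal link between isomonodromy and Whitham dynamics is well known (see [T]), and Xu points to it in [X1]. Varchenko [V] related asymptotic solutions of the $\mathfrak{sl}_2$ KZ equation to crystals.

We do not treat complex $\epsilon$ or non-Hermitian $A$. Nor do we prove the further prediction in [ANXZ] that identifies $\operatorname{Im}\delta_{-1}$ with a period along an open path.

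## 2. Stokes matrices on the real line

Put $\hbar=-2\pi\mathrm i\epsilon$ and $w=2\pi z$, so that (1) reads $\hbar w\partial_wF=(A+wu)F$. In this section $\epsilon$ is fixed and $u$ may have repeated eigenvalues. Let $[A]_u$ be the block diagonal part of $A$ with respect to the eigenspaces of $u$.

On $z>0$ the propagator is unitary. Define solutions $F_0$ and $F_\infty$ by
$$F_0-z^{A/\hbar}\to0\quad(z\to0),\qquad F_\infty-e^{wu/\hbar}z^{[A]_u/\hbar}\to0\quad(z\to\infty).$$
Write $F_0=F_\infty C(u,A)$. Continuing $F_0$ through the lower half-plane gives
$$S=C(-u,A)\,e^{A/2\epsilon}\,C(u,A)^{-1}.\tag3$$
This is the matrix $S_+$ of [ANXZ, X2]. By the standard theory [W], it is block upper triangular for the increasing order of the eigenvalues of $u$, and $[S]_u=e^{[A]_u/2\epsilon}$.

Duhamel's formula and unitarity give two estimates.

**(E1)** $\|F_0(z;u,A)-F_0(z;u',A)\|\le z\|u-u'\|/\epsilon$.

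**(E2)** If $A-A'=[G,u]$, then $F_\infty(z;u,A)-F_\infty(z;u,A')=O(1/z)$. The constant depends only on $\epsilon$ and on bounds for $A,A',G$.

For (E2), note that $(1+G/w)F_\infty(z;u,A')$ solves (1) up to $O(z^{-2})$.

The next lemma is the usual isomonodromy statement, in a form that allows eigenvalues of $u$ to cross. A dot denotes $d/ds$.

**Lemma 1.** *Let the $u(s)$ be commuting Hermitian matrices. Let $A(s)=A_0+[G(s),u(s)]$, where $G$ is smooth and skew-Hermitian, and $A_0$ is constant, Hermitian and commutes with all $u(s)$. Put $B=[G,\dot u]$. If*
$$\hbar\dot A=[B,A],\tag4$$
*then $S$ is constant.*

*Proof.* Put $L=A+wu$ and $M=B+w\dot u$. Since $[B,u]+[\dot u,A]=0$, we have $[M,L]=[B,A]$. Hence
$$[\hbar w\partial_w-L,\ \hbar\partial_s-M]=0.\tag5$$
The function $(1+G/w)e^{wu/\hbar}z^{A_0/\hbar}$ solves the $s$-equation up to $O(1/z)$. Letting $z\to\infty$, we see that transport in $s$ carries $F_\infty(s_0)$ to $F_\infty(s)$. Letting $z\to0$, we see that it carries $F_0(s_0)$ to $F_0(s)g$, where $\hbar\dot g=Bg$ and $g(s_0)=1$.

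Thus $C(s)g=C(s_0)$. The same holds for $-u$, with the same $g$. Since $A(s)=gA(s_0)g^{-1}$, formula (3) gives the result. ∎

**Lemma 2.** *Let $u=u^0+su^1$, with $u^0,u^1$ commuting and Hermitian, and let $A'=[A]_{u^0}$. Then $[S(u,A)]_{u^0}-S(u,A')\to0$ as $s\to0^+$.*

*Proof.* We have $A-A'=[G,u]$ with $G$ bounded as $s\to0$. Evaluate at $z=s^{-1/2}$, and write $\approx$ for equality up to $o(1)$. By (E1) and (E2),
$$F_0(u,A)\approx F_\infty(u^0,A)C(u^0,A)\approx F_0(u^0,A')C(u^0,A)\approx F_0(u,A')C(u^0,A),$$
and $F_\infty(u,A)\approx F_\infty(u,A')$. Hence $C(u,A)\approx C(u,A')C(u^0,A)$, and likewise for $-u$. Therefore
$$S(u,A)\approx C(-u,A')\,S(u^0,A)\,C(u,A')^{-1}.$$
The outer factors commute with $u^0$, and $[S(u^0,A)]_{u^0}=e^{A'/2\epsilon}$. Now use (3). ∎

## 3. Proof of Theorem A

### 3.1 Known results at the caterpillar point

We recall the Gelfand–Tsetlin system [GS]. On Hermitian matrices $H$ whose corner spectra interlace strictly, $\lambda$ is a submersion. For $k<n$, a vector $\phi\in\mathbb R^k$ acts by conjugation with $(\sum_je^{\mathrm i\phi_j}\Pi_j)\oplus1$, where the $\Pi_j$ are the eigenprojections of $H^{(k)}$. These circle actions are the Hamiltonian flows of the $\lambda_j^{(k)}$; this fixes our normalization of the Lie–Poisson bracket. Together they form the *Thimm torus*, which acts simply transitively on the fibres of $\lambda$.

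Let $m_j^{(k)}(H)$ be the minor of $H-\lambda_j^{(k)}$ with rows $1,\dots,k$ and columns $1,\dots,k-1,k+1$. By Cramer's rule, it is a nonzero real multiple of $e_k^*\Pi_j\mathbf h$, where $\mathbf h=(H_{l,k+1})_{l\le k}$. So it is nonzero, is multiplied by $e^{\mathrm i\phi_j}$ under its own circle, and is fixed by the other circles.

Put $d_k=u_{k+1}-u_k$ and $D_k(H)=H^{(k)}\oplus\operatorname{diag}(H_{k+1,k+1},\dots,H_{nn})$.

**Theorem X** (Xu [X2, Theorems 1.1, 1.2 and §7.1]; for (b) see also [X3, Proposition 3.2]). *Let $\epsilon=1$, and let $\Phi(u)$ be a Hermitian solution of the isomonodromy equation on $u_1<\dots<u_n$, with Stokes matrix $S$. There is a unique Hermitian $\Phi_0$ satisfying (a), and every Hermitian matrix arises in this way. Statements (b) and (c) also hold.*

*(a) As all $d_k/d_{k-1}\to\infty$, we have $\Phi=\operatorname{Ad}(g_1\cdots g_{n-1})\Phi_0+o(1)$. Here $g_1=d_1^{D_1(\Phi_0)/2\pi\mathrm i}$, and $g_k=(d_k/d_{k-1})^{D_k(\Phi_0)/2\pi\mathrm i}$ for $k\geq 2$.*

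*(b) $\log\lambda(S^*S)=\lambda(\Phi_0)$, and the map $\Phi_0\mapsto S^*S$ is Thimm equivariant.*

*(c) For strictly interlacing $\Phi_0$,*
$$S_{k,k+1}=(2\pi\mathrm i)^{1-k}e^{((\Phi_0)_{kk}+(\Phi_0)_{k+1,k+1})/4}\sum_{j=1}^k\frac{\prod_{l\ne j}\Gamma(1+\xi_{lj}^{k})\Gamma(\xi_{lj}^{k})}{\prod_l\Gamma(1+\xi_{lj}^{k+1})\prod_l\Gamma(1+\xi_{lj}^{k-1})}\,m_j^{(k)}(\Phi_0),$$
*where $\xi_{lj}^{k'}=(\lambda_l^{(k')}(\Phi_0)-\lambda_j^{(k)}(\Phi_0))/2\pi\mathrm i$.*

We apply this for each fixed $\epsilon$, through $S(u,A;\epsilon)=S(u/\epsilon,A/\epsilon;1)$. No uniformity in (a) is needed.

### 3.2 Slow variables

Adding a scalar to $u$ changes neither $S$ nor the periods, so assume $u_1=0$. For $0<s\le1$ define $u(s)$ by
$$u_1(s)=0,\qquad d_k(s)=s^{1-k}d_k.$$
In (4) we then have $B_{ab}=A_{ab}(\dot u_a-\dot u_b)/(u_a-u_b)$ for $a\neq b$, and $B_{aa}=0$. The derivative along the flow (4) is
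$$\mathcal D=\partial_s+\frac1{\epsilon s}Y_s,\qquad Y_s(A)=\frac{\mathrm i}{2\pi}[sB,A].$$

The vector field $Y_s$ is analytic for $s\in[0,1]$. It is the Hamiltonian field of a quadratic form, so the flow preserves the Lie–Poisson bracket, the spectrum of $A$ and Lebesgue measure. It also preserves the diagonal of $A$.

Let $A_\epsilon(s)$ be the solution with $A_\epsilon(1)=A$. By Theorem X(a,b),
$$\Lambda:=\epsilon\log\lambda(S^*S)=\lim_{s\to0}\lambda(A_\epsilon(s)).\tag6$$

The polynomial $P=\det(y-A-wu(s))$ lies in the real affine space
$$\mathcal P_s=\prod_j(y-wu_j(s))+\{\text{polynomials of degree}<n\},$$
of dimension $N=n(n+1)/2$. Its coefficients Poisson commute [MF]. Since $[B,A]=[M,L]$, they are annihilated by $Y_s$.

We need coordinates on $\mathcal P_s$ that survive at $s=0$. For $1\le m\le k\le n$ put
$$R_m(x)=\operatorname{tr}\textstyle\bigwedge^m\big((x-u(s))^{-1}A\big),\qquad c_m^{(k)}(s,A)=\displaystyle\sum_{j\le k}\operatorname*{Res}_{x=u_j(s)}x^{m-1}R_m(x).$$
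Up to sign, $R_m\prod_j(x-u_j)$ is the degree $n-m$ part of $P$, evaluated at $(1,x)$. So the $c_m^{(k)}$ are affine functions on $\mathcal P_s$.

They are coordinates. Indeed, suppose $c_m^{(k)}=0$ for all $k\ge m$. Then $R_m$ has no pole at $u_j$ for $j>m$, so it equals $\kappa/\prod_{j\le m}(x-u_j)$. The constant $\kappa$ is $c_m^{(m)}=0$.

The functions $c=(c_m^{(k)})$ are rational in $s$ and regular on $[0,1]$. To see this at $s=0$, put $x=s^{2-k}\xi$ and integrate over a large circle in $\xi$. There $x(x-u(s))^{-1}$ is analytic at $s=0$, and its value at $s=0$ tends to $1_k\oplus0$ as $\xi\to\infty$. This also gives
$$c_m^{(k)}(0,A)=\operatorname{tr}\textstyle\bigwedge^mA^{(k)}.$$

Put $b_\epsilon(s)=c(s,A_\epsilon(s))$. Since $\mathcal Dc=\partial_sc$, **the paths $b_\epsilon$ are Lipschitz on $[0,1]$, uniformly in $\epsilon$.**

### 3.3 Almost every trajectory avoids singular curves

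The projective curve $P=0$ is always smooth at infinity, because the $u_j$ are distinct. Call a matrix *regular* if all its eigenspaces are lines. If the curve is smooth, then $A+wu$ is regular for all $w\in\mathbb C$.

**Lemma 3.** *Fix $s>0$.*

*(a) If $A+wu$ is regular for all $w\in\mathbb C$, then $A\mapsto P\in\mathcal P_s$ is a submersion at $A$.*

*(b) The Hermitian $A$ with singular curve form a semialgebraic set of codimension at least two.*

*Proof.* (a) View $L=A+wu$ as an everywhere regular section of $\mathfrak{gl}_n\otimes\mathcal O(1)$ on $\mathbb P^1$. Regularity gives an exact sequence
$$\mathfrak{gl}_n\otimes\mathcal O(-1)\xrightarrow{[L,\cdot]}\mathfrak{gl}_n\otimes\mathcal O\xrightarrow{(\operatorname{tr}L^m\,\cdot\,)_m}\bigoplus_{m=0}^{n-1}\mathcal O(m)\to0.$$
The image of the first map has $H^1=0$, since $H^1(\mathcal O(-1))=0$. So the second map is onto on global sections. Up to constants, it is the differential of the non-leading coefficients of the polynomials $\operatorname{tr}L^{m+1}$. These coefficients are coordinates on $\mathcal P_s$.

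(b) Non-regular matrices have complex codimension three. So the $A$ for which some $A+wu$ is non-regular lie in a complex subvariety of codimension at least two. Its Hermitian points have real codimension at least two.

For any other Hermitian $A$, a singular point of the curve has $w\notin\mathbb R$, since a regular Hermitian matrix has simple spectrum. Its conjugate is then a second singular point. By (a), it suffices to show that curves with two singular points have codimension at least two in the complexification of $\mathcal P_s$.

On this constructible set, the map forgetting the constant term of $P$ is finite-to-one. Its image is not dense, because adding a generic linear form to a polynomial makes its critical values distinct. ∎

The next proposition uses the principle that volume-preserving flows avoid small sets (compare [Ai]). Our flow has speed of order $1/\epsilon$, but the discriminant is a slow variable.

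**Proposition 4.** *For almost every $A$, some sequence $b_{\epsilon_l}$ with $\epsilon_l\to0$ converges uniformly to a path $\beta$ with two properties:*

- *$\beta(s)$ defines a smooth curve for every $s\in(0,1]$;*
- *$\beta(0)$ corresponds to strictly interlacing corner spectra.*

*Proof.* Express the discriminant of the projective curve in the coordinates $b=c$. Multiply it by a power of $s$ to obtain a polynomial $\mathrm{Disc}(s,b)$ in $b$ that is regular for $s\in[0,1]$ and not identically zero at $s=0$. Put
$$f(s,A)=\mathrm{Disc}(s,c(s,A)),\qquad f_*(A)=\min_{0\le s\le1}|f(s,A)|.$$

The image of $c(0,\cdot)$ has interior, so $f(0,\cdot)\not\equiv0$. By Lemma 3(b), the zeros of $f$ with $s>0$ form a semialgebraic set of dimension at most $n^2-1$. Hence $f_*>0$ almost everywhere.

Fix a ball $\mathcal B=\{\operatorname{tr}A^2\le R\}$, which is invariant under the flow. Being semialgebraic, $f_*$ satisfies a nontrivial polynomial relation $\sum_ja_j(A)f_*^j=0$. After dividing by a power of $f_*$, we may assume $a_0\not\equiv0$. Then $|a_0|\le Cf_*$ almost everywhere on $\mathcal B$, so $\log f_*$ is integrable there.

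The function $f(\cdot,A)$ is rational of bounded degree, so it has boundedly many intervals of monotonicity. Therefore
$$\int_{\mathcal B}\int_0^1\Big|\frac{\partial_sf}f\Big|\,ds\,dA\le C\int_{\mathcal B}\big(1+|\log f_*|\big)\,dA<\infty.$$
Now $\mathcal Df=\partial_sf$, and the flow preserves measure. It follows that
$$\int_{\mathcal B}\sup_s\big|\log|\mathrm{Disc}(s,b_\epsilon(s))|\big|\,dA\le\int_{\mathcal B}\big|\log|f(1,A)|\big|\,dA+\int_{\mathcal B}\int_0^1\Big|\frac{\partial_sf}f\Big|\,ds\,dA.$$
The right side is finite and independent of $\epsilon$.

Let $E(b)$ be the polynomial for which $E(c(0,A))$ is the product of the resultants of the characteristic polynomials of consecutive corners of $A$. Since $b_\epsilon(0)=\lim_{s\to0}c(0,A_\epsilon(s))$, measure preservation and Fatou's lemma give
$$\int_{\mathcal B}\big|\log|E(b_\epsilon(0))|\big|\,dA\le\int_{\mathcal B}\big|\log|E(c(0,A))|\big|\,dA<\infty.$$

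Apply Fatou's lemma to the sum of the two $\epsilon$-dependent integrands, along $\epsilon=1/l$. For almost every $A$, both stay bounded along a subsequence. By Arzelà–Ascoli, a further subsequence converges to a path $\beta$. It satisfies $\mathrm{Disc}(s,\beta(s))\ne0$ for all $s$, and $E(\beta(0))\ne0$. ∎

Fix such an $A$ and $\beta$. Let $\mathcal T\subset[0,1]\times\mathbb R^N$ be a thin tube about the graph of $\beta$, and put
$$\mathcal N=\{(s,A'):(s,c(s,A'))\in\mathcal T\}.$$
The map $\mathcal N\to\mathcal T$ is proper. It is a submersion by Lemma 3(a) and §3.1. Hence it is a trivial fibre bundle whose fibre is the Thimm torus.

The spectrum of $A$ is constant along $\beta$, and it is simple at $s=0$. So it is simple throughout $\mathcal N$. For $s>0$, the curves $\Sigma$ therefore form a locally trivial family of genus $g=(n-1)(n-2)/2$ with $2n$ real punctures.

### 3.4 WKB periods are formal first integrals

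Call a series $f=\sum_{m\ge0}\epsilon^mf_m$ with $f_m\in C^\infty(\mathcal N)$ a *formal integral* if $\mathcal Df=0$ coefficientwise. Its truncation $f^{[m]}=\sum_{l\le m}\epsilon^lf_l$ then satisfies the exact identity
$$\mathcal Df^{[m]}=\epsilon^m\,\partial_sf_m.\tag7$$

Let $s>0$, and put $\nabla=L-\hbar w\partial_w$. Away from the ramification points of $w:\Sigma\to\mathbb C^\times$, the eigenvalue $y$ of $L$ is simple. There we can solve
$$\nabla e=pe,\qquad e=e_0+\hbar e_1+\cdots,\qquad p=y+\hbar p_1+\cdots\tag8$$
recursively, with $e_0$ nowhere zero. The vector $e$ is unique up to an invertible scalar series. For a loop $\gamma$ avoiding the ramification points, define
$$J_\gamma=\operatorname{Re}\frac1{2\pi\mathrm i}\oint_\gamma p\,\frac{dw}w\in\mathbb R[[\epsilon]].$$
Rescaling $e$ changes the normalized integral by an element of $\hbar\mathbb Z$, which is imaginary. So $J_\gamma$ is well defined. Its coefficients are real analytic in $(s,A)$.

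**Lemma 5.** *$J_\gamma$ depends only on the class of $\gamma$ in $H_1(\Sigma,\mathbb Z)$, and $\mathcal DJ_\gamma=0$.*

*Proof.* For the first claim, it suffices to consider a small loop around a ramification point, say of index $r$. Since $\Sigma$ is smooth, the $r$ sheets meeting there are separated from the other eigenvalues over a small disc.

Formal block diagonalization [W] gives a $\nabla$-invariant formal subbundle of rank $r$, holomorphic on that disc. By uniqueness, it contains the $r$ branches of $e$. Their wedge product equals a holomorphic generator of its determinant times a scalar series $h$. Around the boundary circle, $h$ is single-valued up to sign. Thus
$$\oint_\gamma p\,\frac{dw}w=-\hbar\oint d\log h\in\pi\mathrm i\hbar\,\mathbb Z,$$
and $J_\gamma=0$.

For the second claim, put $e'=(M-\hbar\mathcal D)e$. By (5),
$$(\nabla-p)e'=-\hbar(\mathcal Dp)\,e.$$
On the quotient by the line of $e$, the operator $\nabla-p$ has invertible leading term $L-y$. So $e'=qe$ for a scalar series $q$. Substituting gives $\mathcal Dp=w\partial_wq$, which integrates to zero around $\gamma$. ∎

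**Lemma 6.** *There are flat families of cycles $\gamma_j^{(k)}$ over $\mathcal T\cap\{s>0\}$ whose series $J_j^{(k)}$ extend to formal integrals on all of $\mathcal N$, with*
$$J_j^{(k)}\big|_{s=0}=\lambda_j^{(k)}(A)\quad\text{to all orders in }\epsilon.$$
*Complex conjugation sends each $\gamma_j^{(k)}$ to its negative.*

*Proof.* Put $w=s^{k-2}\xi$, with $\xi$ on a small fixed circle about $0$. For $l\le k$, the function $wu_l(s)$ is polynomial in $s$. For $l>k$, its reciprocal is analytic in $s$ and vanishes at $s=0$.

Divide the rows $l>k$ of (8) by $wu_l(s)$. The resulting system is analytic at $s=0$. There it says that $e\in\mathbb C^k$ and
$$\big(A^{(k)}+\xi u^\circ-\hbar\xi\partial_\xi-p\big)e=0\tag9$$
for a constant diagonal matrix $u^\circ$.

Normalize $e$ by $v^*e=1$, where $v$ is a unit eigenvector of $A^{(k)}$ for the simple eigenvalue $\lambda_j^{(k)}$. At $s=\hbar=\xi=0$, the linearization in $(e,p)$ is invertible. The implicit function theorem, followed by recursion in $\hbar$, now gives a solution on the circle. All its coefficients are analytic in $(s,A)$ for small $s$, including $s=0$.

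For small $s>0$, its leading term lifts the anticlockwise circle to a loop $\gamma_j^{(k)}$ on $\Sigma$. Conjugation reverses this loop. Extend its class by parallel transport over the simply connected set $\mathcal T\cap\{s>0\}$, and apply Lemma 5.

At $s=0$ the coefficients of $p$ are holomorphic inside the circle. Setting $\xi=0$ in (9) gives $p=\lambda_j^{(k)}$ there, to all orders. The residue theorem finishes the proof. ∎

### 3.5 The periods are coordinates

Write $J=(J_j^{(k)})$. Its leading term is the vector $I=I(s,b)$ of periods, which are real because the cycles are anti-invariant. We claim that $b\mapsto I(s,b)$ is a local diffeomorphism for every $s$.

At $s=0$ this map sends polynomials to their simple roots, so the claim holds for small $s$. Hence the $N$ cycles are linearly independent, and this persists under parallel transport. The anti-invariant part of $H_1(\Sigma,\mathbb Q)$ has dimension $g+2n-1=N$, so the cycles span it.

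Now let $s>0$. A real variation $\delta P$ changes $y\,dw/w$ by the real differential
$$\eta=-\frac{\delta P}{\partial_yP}\,\frac{dw}w .$$
It is holomorphic on $\Sigma$. Since $\deg\delta P<n$, it has at most simple poles at the punctures.

Suppose $\delta I=0$. Then all anti-invariant periods of $\eta$ vanish, including its residues. So $\eta$ is holomorphic on the compact curve. All its periods are real, because $\gamma-\bar\gamma$ is anti-invariant for every $\gamma$. Hence $\eta=0$. Thus $\delta P$ vanishes on a reduced curve of degree $n$, and $\delta P=0$. This proves the claim.

By (7) with $m=1$, the function $I$ varies by $O(\epsilon)$ along any trajectory that stays in a compact subset of $\mathcal N$. Apply this to the sequence in Proposition 4. It shows that $I(s,\beta(s))$ is a constant $I^0$, which interlaces strictly.

We may therefore shrink $\mathcal T$ so that $(s,I)$ identifies it with $[0,1]\times U$, where $U$ is a small ball about $I^0$. The same estimate and a first-exit argument give the following.

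> **Trapping.** For small $\epsilon$, trajectories that start in a given compact subset of $\mathcal N$ stay in a fixed compact subset as $s$ decreases to $0$.

From now on, $A$ ranges over a compact subset of the open set $\{A:(1,A)\in\mathcal N\}$. By (6), (7) and Lemma 6, for every $m$,
$$J^{[m]}(s,A_\epsilon(s))=\Lambda+O(\epsilon^ms).\tag{10}$$
Let $\mathcal O_u$ be the union of these open sets. It has full measure by Proposition 4. Taking $s=1$ in (10) proves **parts 1 and 2**.

### 3.6 Angles

Let $a,a'$ range over pairs $(j,k)$ with $k<n$. The Hamiltonian fields of the $I_a$ commute and frame the fibres of $\mathcal N\to\mathcal T$. The Liouville–Arnold construction gives smooth angles $\theta_a:\mathcal N\to\mathbb R/2\pi\mathbb Z$ in which these fields are constant on each fibre. By §3.1, we can arrange that $\theta_a=\arg m_a$ at $s=0$.

A formal integral that vanishes at $s=0$ is zero. Indeed, trapping and (7) give $f^{[m]}=O(\epsilon^m)$ at every point, for every $m$. Since $\mathcal D$ is a derivation of the Poisson bracket, this applies to $\{J_a,J_{a'}\}$. So the formal Hamiltonian fields $\mathcal X_a$ of the $J_a$ preserve $J$ and commute with each other. They also commute with $\mathcal D$.

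Use $(s,J,\theta)$ as formal coordinates. On each torus the coframe dual to $(\mathcal X_a)$ is closed. Hence it has the form
$$\mathsf n(s,J)\,d\theta+dh,$$
where $\mathsf n$ is an invertible matrix series and $h=O(\epsilon)$ has mean zero. Put $\vartheta=\theta+\mathsf n^{-1}h$. Then $\mathcal X_a\vartheta_{a'}$ depends only on $(s,J)$. At $s=0$ we have $\vartheta=\theta$ and $\mathcal X_a\vartheta_{a'}=\delta_{aa'}$.

Set $\varpi=\epsilon s\,\mathcal D\vartheta$, a formal series with smooth coefficients on $\mathcal N$. Then
$$\mathcal X_a\varpi_{a'}=\epsilon s\,\mathcal D(\mathcal X_a\vartheta_{a'}).$$
The right side is constant on each torus, and the left side has mean zero in $\vartheta$. So both vanish. We conclude that
$$\mathcal X_a\vartheta_{a'}=\delta_{aa'},\qquad\varpi=\varpi(s,J).\tag{11}$$
The restriction $\varpi^\circ=\varpi|_{s=0}=Y_0\theta$ does not depend on $\epsilon$.

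**Proof of part 4.** The leading term of (11) shows that the $I_a$ are action variables; the $I_j^{(n)}$ are the eigenvalues of $A$. They are single-valued on $\mathcal O_u$ because they are limits of $\Lambda$.

Suppose two points of $\mathcal O_u$ have the same value of $I$. The corresponding curves $I=\mathrm{const}$ in their tubes agree near $s=0$, together with their cycles. By local invertibility of $I(s,\cdot)$, they agree up to $s=1$. So the two points lie on the same torus.

Finally, (6) and measure preservation show that $\Lambda$ and $\lambda$ have the same distribution on every ball $\mathcal B$. Since $\Lambda\to I$ almost everywhere, $I$ has this distribution too. ∎

We now integrate the angles. Let $\varpi^{[m]}$ be the truncation of $\varpi$ in the variables $(s,J)$. The function
$$\epsilon s\,\mathcal D\vartheta^{[m]}-\varpi^{[m]}(s,J^{[m]})$$
is smooth in $(\epsilon,s,A)$. It is $O(\epsilon^{m+1})$ and vanishes at $s=0$, so it is $O(\epsilon^{m+1}s)$. With (10), this gives along a trajectory
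$$\frac{d\vartheta^{[m]}}{ds}=\frac{\varpi^{[m]}(s,\Lambda)}{\epsilon s}+O(\epsilon^{m-1}).$$
Hence the following limit exists modulo $2\pi$:
$$\lim_{s\to0}\Big(\arg m_a(A_\epsilon(s))-\frac{\varpi_a^\circ(\Lambda)}\epsilon\log s\Big)=\vartheta_a^{[m]}(1,A)-\int_0^1\frac{\varpi_a^{[m]}(s,\Lambda)-\varpi_a^\circ(\Lambda)}{\epsilon s}\,ds+O(\epsilon^{m-1}).\tag{12}$$

Call an angle *expandable* if, modulo $2\pi$, it has a locally uniform asymptotic expansion in $\epsilon^{-1}\mathbb R[[\epsilon]]$. Since $m$ is arbitrary, part 2 shows that the limit (12) is expandable.

Let $\Phi_0$ be the boundary value for $(u/\epsilon,A/\epsilon)$. Theorem X(a) and the transformation rule for $m_j^{(k)}$ give, as $s\to0$,
$$\arg m_j^{(k)}(A_\epsilon(s))=\arg m_j^{(k)}(\Phi_0)-\frac{A_{kk}-\Lambda_j^{(k)}}{2\pi\epsilon}\log\frac{d_{k-1}(s)}\epsilon-\frac{\Lambda_j^{(k)}-A_{k+1,k+1}}{2\pi\epsilon}\log\frac{d_k(s)}\epsilon+o(1).$$
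The term with $d_{k-1}$ is absent for $k=1$. The coefficient of $\log s$ must agree with that in (12). Comparing constant terms, we find that
$$\arg m_j^{(k)}(\Phi_0)+\frac{A_{kk}-A_{k+1,k+1}}{2\pi\epsilon}\log\epsilon\quad\text{is expandable.}\tag{13}$$

Let $t_j^{(k)}$ be the $j$-th summand of $S_{k,k+1}$ in Theorem X(c), including the prefactor. By Stirling's formula, for real $x\ne0$ and $\kappa\in\{0,1\}$,
$$\arg\Gamma\Big(\kappa+\frac{x}{2\pi\mathrm i\epsilon}\Big)-\frac{x}{2\pi\epsilon}\log\epsilon$$
is expandable. In $t_j^{(k)}$, the numbers $x$ are differences of components of $\Lambda$. They stay away from zero by strict interlacing. Their sum over the numerator minus their sum over the denominator is
$$2\sum_l\Lambda_l^{(k)}-\sum_l\Lambda_l^{(k+1)}-\sum_l\Lambda_l^{(k-1)}=A_{kk}-A_{k+1,k+1}.$$
So the Gamma factors supply exactly the logarithmic term in (13). Thus **each $\arg t_j^{(k)}$ is expandable.**

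### 3.7 Minors

Choose singular value decompositions $S^{(k)}r_j^{(k)}=\sigma_j^{(k)}l_j^{(k)}$, with unit vectors and $\sigma_j^{(k)}=e^{\Lambda_j^{(k)}/2\epsilon}$. Let $\mathbf s_k=(S_{l,k+1})_{l\le k}$. Inner products are antilinear in the first slot, and we regard $\mathbb C^k$ as a subspace of $\mathbb C^{k+1}$.

The level-$k$ Thimm action on $S^*S$ fixes $S^{(k)}$ and multiplies $\mathbf s_k$ by $\sum_je^{\mathrm i\phi_j}l_j^{(k)}l_j^{(k)*}$. Comparing Fourier coefficients of $S_{k,k+1}$, and using Theorem X(b), we get
$$t_j^{(k)}=\langle e_k,l_j^{(k)}\rangle\langle l_j^{(k)},\mathbf s_k\rangle.$$
By parts 1 and 2, all the ratios $\sigma_j^{(k)}/\sigma_j^{(k+1)}$ and $\sigma_{j+1}^{(k+1)}/\sigma_j^{(k)}$ are at most $\rho=e^{-c/\epsilon}$, for some $c>0$.

The next lemma is a version of the tropical estimates of Alekseev, Lane and Li [ALL].

**Lemma 7.** *We have $\Delta_i^{(k)}(S)=\pm\,\sigma_1^{(k)}\cdots\sigma_i^{(k)}\,\tau\,(1+O(\rho))$, where $\tau$ is a Laurent monomial in the phases $\tau_j^{(l)}=t_j^{(l)}/|t_j^{(l)}|$. The sign and the monomial depend only on $i$ and $k$.*

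*Proof.* Write $\approx$ for equality up to $O(\rho)$. On $\operatorname{span}(r_j^{(k)},\dots,r_k^{(k)})$, the operator $S^{(k+1)}$ has norm $\sigma_j^{(k)}$. So this space is $O(\rho)$-close to $\operatorname{span}(r_{j+1}^{(k+1)},\dots,r_{k+1}^{(k+1)})$.

The same argument for the inverse matrices shows that $\operatorname{span}(l_1^{(k)},\dots,l_j^{(k)})$ is $O(\rho)$-close to $\operatorname{span}(l_1^{(k+1)},\dots,l_j^{(k+1)})$. By induction on $k$, we can choose phases so that
$$l_j^{(k)}\approx e_j,\qquad r_j^{(k)}\approx\overline{z_j^{(k)}}\,e_{k+1-j},\qquad|z_j^{(k)}|=1.$$
The top singular value dominates $\bigwedge^iS^{(k)}$. Hence
$$\Delta_i^{(k)}=(-1)^{i(i-1)/2}\prod_{j\le i}\sigma_j^{(k)}z_j^{(k)}\cdot(1+O(\rho)).$$

It remains to express the $z_j^{(k)}$. Let $p_j^{(k)}$ be the phase of the last coordinate of $r_j^{(k)}$. This coordinate is nonzero by strict interlacing. Since $S$ is triangular with positive diagonal, $p_j^{(k)}$ is also the phase of the last coordinate of $l_j^{(k)}$. Put $q_j^{(k)}=p_j^{(k)}z_j^{(k)}$. Then $p_k^{(k)}\approx1\approx q_1^{(k)}$.

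Computing $\langle l_j^{(k)},S^{(k+1)}r_m^{(k+1)}\rangle$ in two ways gives
$$\sigma_m^{(k+1)}\langle l_j^{(k)},l_m^{(k+1)}\rangle=\sigma_j^{(k)}\langle r_j^{(k)},r_m^{(k+1)}\rangle+\langle l_j^{(k)},\mathbf s_k\rangle\langle e_{k+1},r_m^{(k+1)}\rangle.$$
For $m=j$, the first term on the right is negligible. For $m=j+1$, the left side is negligible. Taking phases,
$$\tau_j^{(k)}\approx p_j^{(k)}/p_j^{(k+1)}\approx-\,q_j^{(k)}/q_{j+1}^{(k+1)}.$$
These recursions express every $p$ and $q$, and hence every $z=q/p$, as a signed monomial in the $\tau$'s up to $O(\rho)$. ∎

Since $\rho$ is exponentially small, Lemma 7, part 2 and §3.6 give **part 3**. Theorem A is proved. ∎

## 4. Proof of Theorem B

### 4.1 Known results on shift of argument algebras

Choose root vectors with $(x_\alpha,x_{-\alpha})=1$ and $x_\alpha^*=x_{-\alpha}$. For $\xi\in\mathfrak h$ put
$$K_\xi=\frac12\sum_{\alpha>0}\frac{\alpha(\xi)}{\alpha(\chi)}(x_\alpha x_{-\alpha}+x_{-\alpha}x_\alpha).$$
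We use three facts. The first two are from [FFR] and [HKRW]; the crystal structure is constructed in [HKRW, §12].

**(F1)** The commutative algebras $\mathcal A_\chi$ form an algebraic family of filtered subalgebras for regular $\chi$. Each contains $\mathfrak h$ and all $K_\xi$. The algebra $\operatorname{gr}\mathcal A_\chi$ is generated by the coefficients in $t$ of the functions $x\mapsto f(\chi+x/t)$, for invariant polynomials $f$. For real $\chi$, the algebra $\mathcal A_\chi$ has simple spectrum on $V$, with orthogonal eigenlines.

**(F2)** Let $\chi$ tend, within the dominant chamber, to a generic point $\chi^0$ of its wall $\alpha_i=0$. Then the eigenlines have limits. The Chevalley generators $e_i,f_i$ send limit lines to limit lines or to zero. Transporting these maps back to $\chi$ defines the operators $\tilde e_i,\tilde f_i$, and the resulting crystal is $\mathbf B$.

**(F3)** (Rybnikov [R].) For $\chi$ outside a countable union of proper subvarieties, $\operatorname{gr}\mathcal A_\chi$ is the Poisson centralizer of the symbols of the $K_\xi$. Consequently $\mathcal A_\chi$ is the centralizer of the $K_\xi$ in $U(\mathfrak g)$.

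Put $\chi(s)=\chi^0+s(\chi-\chi^0)$ for $0<s\le1$, and let $K=K_{\dot\chi}$ be evaluated at $\chi(s)$. Extend the $v_b$ to analytic unit eigenvectors $v_b(s)$ of $\mathcal A_{\chi(s)}$ with $\langle v_b,\dot v_b\rangle=0$. Write $Kv_b=k_bv_b$.

The eigenprojections are bounded semialgebraic functions of $s$, so they have bounded variation. Hence
$$\int_0^1\|\dot v_b\|\,ds<\infty.\tag{14}$$

Write $\Omega=\Omega_0+\sum_{\alpha>0}\Omega_\alpha$, where $\Omega_\alpha=x_\alpha\otimes x_{-\alpha}+x_{-\alpha}\otimes x_\alpha$. The coproduct of $K$ is
$$\Delta K=K\otimes1+1\otimes K+\sum_{\alpha>0}\frac{\alpha(\dot\chi)}{\alpha(\chi(s))}\Omega_\alpha,\tag{15}$$
and it commutes with $\Omega$.

### 4.2 Degenerate eigenlines do not couple

**Proposition 8.** *If $a\ne b$ and $k_a(s)=k_b(s)$, then $\langle v_a(s),\dot v_b(s)\rangle=0$.*

*Proof.* We abbreviate $\chi(s)$ to $\chi$.

*Step 1: two commuting operators.* Let $\mathsf M=U(\mathfrak n_-)\otimes\mathbb C[\nu]$ be the Verma module with indeterminate highest weight $\nu$. On $(U(\mathfrak g)\otimes\mathsf M)((t^{-1}))$, consider the left action of
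$$H=1\otimes\chi+t^{-1}\Omega,\qquad H'=t\,(1\otimes\dot\chi)+\Delta K.$$
By (15),
$$[H,H']=0,\qquad\partial_sH=\partial_tH'.\tag{16}$$

The eigenvalues of $\chi$ on $\mathsf M$ are $\nu(\chi)-\beta(\chi)$, with $\beta$ a sum of positive roots. Here $\beta(\chi)>0$ unless $\beta=0$. So formal perturbation theory gives a spectral projection $\Pi$ of $H$ deforming the projection onto the highest weight line. It is the residue at $x=\nu(\chi)$ of the Neumann series of $(x-H)^{-1}$, and it commutes with $H'$.

Let $\pi$ extract the coefficient of the highest weight vector. The image of $\Pi$ is a free right module of rank one over $U(\mathfrak g)[\nu]((t^{-1}))$. It has a unique generator $\Psi$ with $\pi\Psi=1$. Put $\Psi^\vee=\pi\Pi$, and define
$$\bar H=\Psi^\vee H\Psi,\qquad\bar H'=\Psi^\vee H'\Psi,\qquad\mathsf C_s=\Psi^\vee\partial_s\Psi,\qquad\mathsf C_t=\Psi^\vee\partial_t\Psi.$$
Their coefficients are polynomial in $\nu$ and rational in $\chi$, with no poles in the open chamber.

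We have $H\Psi=\Psi\bar H$ and $\Psi^\vee H=\bar H\Psi^\vee$, and likewise for $H'$. Differentiating these relations and using (16) gives
$$[\bar H,\bar H']=0,\qquad\partial_s\bar H+[\mathsf C_s,\bar H]=\partial_t\bar H'+[\mathsf C_t,\bar H'].\tag{17}$$

*Step 2: expansion in $\nu$.* At $\nu=0$, the map $\pi$ is the quotient onto the trivial module. So $\pi H=0$, $\pi H'=K\pi$ and $\Psi^\vee=\pi$ there. It follows that $\bar H=0$, $\bar H'=K$ and $\mathsf C_s=\mathsf C_t=0$ at $\nu=0$.

Expand by degree in $\nu$:
$$\bar H=Q+Q_2+\cdots,\qquad\bar H'=K+K_1+\cdots,\qquad\mathsf C_t=\mathsf C_1+\cdots.$$
Then (17) gives
$$[Q,K]=0,\qquad[Q,K_1]=[K,Q_2],\qquad\partial_sQ=\partial_tK_1+[\mathsf C_1,K].\tag{18}$$

*Step 3: the coefficients of $Q$ generate $\mathcal A_\chi$.* The construction works for any direction $\dot\chi$, and $Q$ does not depend on that direction. So $Q$ commutes with every $K_\xi$. By (F3), its coefficients lie in $\mathcal A_\chi$ for generic $\chi$. By continuity, this holds throughout the chamber.

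The recursion $H\Psi=\Psi\bar H$ shows that the coefficients of $t^{-m}$ in $\Psi$ and $\bar H$ have filtration degree at most $m$ in $U(\mathfrak g)$. Their degree-$m$ symbols, evaluated at $x\in\mathfrak g$, solve the same eigenvalue problem for $\chi+x/t$ acting on $\mathsf M$.

The element $\chi+x/t$ is formally conjugate to a series
$$\eta=\chi+\sum_{m\ge1}\eta_m(x)t^{-m}\in\mathfrak h[[t^{-1}]].$$
So the eigenvalue is $\nu(\eta)$, which is linear in $\nu$. Thus every component of every $\eta_m$ is the symbol of a coefficient of $Q$.

For invariant $f$ we have $f(\chi+x/t)=f(\eta)$. By (F1), these symbols therefore generate $\operatorname{gr}\mathcal A_\chi$. Hence the coefficients of $Q$ generate $\mathcal A_\chi$.

*Step 4: matrix entries.* By Step 3 and simplicity of the spectrum, $Q$ is diagonal in the basis $(v_b)$. Its eigenvalues $Q_b$ are distinct elements of the integral domain $\mathbb C[\nu]((t^{-1}))$.

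Suppose $k_a=k_b$. The $(a,b)$ entry of the second identity in (18) gives $(K_1)_{ab}=0$. The third identity then gives $(\partial_sQ)_{ab}=0$. On the other hand, differentiating $Qv_b=Q_bv_b$ gives
$$(\partial_sQ)_{ab}=(Q_b-Q_a)\langle v_a,\dot v_b\rangle.$$
Hence $\langle v_a,\dot v_b\rangle=0$. ∎

### 4.3 The adiabatic limit

Consider the Casimir equation on $V$:
$$\hbar\dot\psi=-K\psi.\tag{19}$$
Following Kato [K], write $\psi=\sum_ac_ae^{-\phi_a/\hbar}v_a(s)$, where $\phi_a=\int_1^sk_a$. Then $\dot c=\mathsf N_\epsilon c$, with
$$(\mathsf N_\epsilon)_{ab}=-\langle v_a,\dot v_b\rangle\,e^{(\phi_a-\phi_b)/\hbar}.$$
This matrix is skew-Hermitian. By (14), it is dominated by an integrable function independent of $\epsilon$. So there is a unitary fundamental solution $c_\epsilon(s)$ on $[0,1]$ with $c_\epsilon(0)=1$.

If $k_a\equiv k_b$, then $(\mathsf N_\epsilon)_{ab}\equiv0$ by Proposition 8 and our normalization. Otherwise $k_a-k_b$ has isolated zeros, and the Riemann–Lebesgue lemma applies away from them. Hence $\mathsf R_\epsilon(s)=\int_0^s\mathsf N_\epsilon$ tends to zero uniformly. Integration by parts gives
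$$c_\epsilon(s)-1=\mathsf R_\epsilon(s)c_\epsilon(s)-\int_0^s\mathsf R_\epsilon\mathsf N_\epsilon c_\epsilon,$$
which tends to zero uniformly as $\epsilon\to0$.

Let $\psi_b$ be the solution of (19) given by the $b$-th column of $c_\epsilon$, and put $v_b^\epsilon=\psi_b(1)$. These vectors are orthonormal, and $v_b^\epsilon\to v_b$. For fixed $\epsilon$, the vector $\psi_b(s)$ equals a phase times $v_b(0)$, up to $o(1)$ as $s\to0$.

It remains to compute $X_i$ in this basis.

*Transport.* Let $\mathcal U(s)$ be the tensor product of the propagators of (19) on $V$ and on $W$. It commutes with $\mathfrak h\otimes1$ and $1\otimes\mathfrak h$. For the pair $(1\otimes\chi(s),-\Omega)$, formula (15) shows that the matrix $B$ of Lemma 1 is
$$K\otimes1+1\otimes K-\Delta K.$$
It follows that $A(s)=-\mathcal U^{-1}\Omega\,\mathcal U$ solves (4). By Lemma 1, the matrix $\mathcal U^{-1}S(1\otimes\chi(s),-\Omega)\,\mathcal U$ is constant.

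The weight spaces $W_\mu$ and $W_{\mu-\alpha_i}$ are lines, on which the propagator acts by phases. Therefore
$$|\langle\psi_a(s),X_i(s)\psi_b(s)\rangle|\quad\text{is independent of }s.\tag{20}$$

*The wall.* We evaluate (20) as $s\to0$. By Lemma 2, we may replace $-\Omega$ by $A'=-\Omega_0-\Omega_{\alpha_i}$. We may also replace the $\psi_b(s)$ by the $v_b(0)$.

By (F2), $v=v_b(0)$ lies in an irreducible $\mathfrak{sl}_2$-string. Hence $\|e_iv\|^2=p(r+1)$, and $e_iv$ is proportional to $v_{\tilde e_ib}(0)$.

If $p=0$, the line $v\otimes W_\mu$ is invariant under $A'$ and $1\otimes\chi(s)$. So (20) vanishes for all $a$.

If $p>0$, the plane $e_iv\otimes W_{\mu-\alpha_i}+v\otimes W_\mu$ is invariant. So (20) vanishes unless $a=\tilde e_ib$. Put $m=\tfrac d2(r+1-p)-(\operatorname{wt}b,\mu)$. On this plane, $A'$ has:

- diagonal entries $m\pm\frac d2(r+1-p)$;
- off-diagonal entries of modulus $d\sqrt{p(r+1)}$;
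- eigenvalues $m\pm\frac d2(r+1+p)$.

Its Stokes matrix is triangular with known diagonal, and $\operatorname{tr}S^*S=\operatorname{tr}e^{A'/\epsilon}$ by (3). So the squared modulus of its off-diagonal entry is
$$2e^{m/\epsilon}\Big(\cosh\frac{d(r+1+p)}{2\epsilon}-\cosh\frac{d(r+1-p)}{2\epsilon}\Big).$$
This equals $x_b^2$ as defined in (2). Evaluating (20) at $s=1$ gives $X_iv_b^\epsilon=\zeta_bx_bv^\epsilon_{\tilde e_ib}$.

Since $\tilde e_i$ is injective where it is nonzero, this is a singular value decomposition of $X_i$. The statement about the polar decomposition follows. Theorem B is proved. ∎

### 4.4 The eigenvectors must be corrected

Take $\mathfrak g=\mathfrak{gl}_3$, $V=\mathfrak{sl}_3$ and $i=1$. Choose the path with $\alpha_1(\chi(s))=sa_1$ and $\alpha_2(\chi(s))=a_2$. On the zero weight space,
$$K=\frac2s\Big(\Pi_{\alpha_1}+\frac{sa_1}{sa_1+a_2}\Pi_{\alpha_1+\alpha_2}\Big),$$
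where $\Pi_\alpha$ is the orthogonal projection onto $\alpha$.

Label the two eigenvectors $v_a,v_b$ so that $\tilde e_1a=0$. The two projections do not commute, and the coefficient $sa_1/(sa_1+a_2)$ has nonzero derivative. Hence $k_a\ne k_b$ and $\langle v_a,\dot v_b\rangle\ne0$ on $(0,1]$.

The function $g=\langle v_a,\dot v_b\rangle/(k_a-k_b)$ is analytic on $[0,1]$, with $g(0)=0$ and $g(1)\neq0$. One integration by parts in the equation for $c_\epsilon$, followed by the Riemann–Lebesgue lemma, gives
$$|\langle v_a,v_b^\epsilon\rangle|=2\pi|g(1)|\,\epsilon+o(\epsilon).$$
Since $X_1v_a^\epsilon=0$, we obtain
$$\|X_1v_a\|\sim2\pi|g(1)|\,\epsilon\,x_b.$$

Thus $X_1v_a$ has the same exponential order as $X_1v_b$, although $\tilde e_1a=0$. Moreover, the prefactor $\epsilon$ is incompatible with the form $e^{\phi/\epsilon}(1+O(\epsilon))$ postulated in [X1, Assumption 1]. The correspondence must therefore be stated with corrected vectors or with polar parts, as in Theorem B.
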